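\documentclass[11pt]{amsart}
\usepackage[margin=1.15in]{geometry}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\step}[1]{\medskip\noindent{\it Step #1:}}

\title[Uniqueness of blow-downs]{Uniqueness of blow-downs for the one-phase free boundary problem in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every entire classical solution of the one-phase Bernoulli problem in $\R^3$ has a unique blow-down. We assume nothing about stability, Morse index, topology, non-degeneracy or integrability. The main case is that of multiplicity two, where the blow-downs are wedges $c|x\cdot e|$ and the slope $c$ is a continuous parameter which the Weiss energy does not detect. We show that, up to summable errors, the slope can only drift away from a universal constant $c_*\approx0.5187$. The same estimate shows that cones in $\R^3$ with an isolated singularity can degenerate only to wedges of slope $0$, $c_*$ or $1$.
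\end{abstract}

\maketitle

\section{Introduction}

We study the behavior at infinity of solutions $u:\R^d\to[0,\infty)$ of the one-phase Bernoulli problem
\begin{equation}\label{e:fb}
\Delta u=0\ \text{ in }\Omega:=\{u>0\},\qquad |\nabla u|=1\ \text{ on }\partial\Omega .
\end{equation}
A continuous solution is \emph{classical} if $\partial\Omega$ is a smooth hypersurface, $\Omega$ lies locally on one side of it, and $u$ is smooth up to $\partial\Omega$. For entire solutions we always assume $\partial\Omega\ne\emptyset$. By the monotonicity formula of Weiss \cite{W}, the rescalings $u_r(x)=u(rx)/r$ converge along subsequences $r\to\infty$ to one-homogeneous functions, the \emph{blow-downs} of $u$. The basic question is whether the limit depends on the subsequence.

The known general results concern \emph{regular cones}, that is, nonzero one-homogeneous solutions which are classical away from the origin. Engelstein, Spolaor and Velichkov \cite{ESV} proved that such cones are unique as blow-ups of minimizers. Engelstein, Restrepo and Zhao \cite{ERZ} treated blow-ups and blow-downs of non-minimizing solutions when the cone is integrable through rotations. Carducci and Velichkov \cite{CV} then removed the integrability assumption for blow-ups.

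Non-minimizing solutions have a second kind of blow-down, to which these methods do not apply. These are the \emph{wedges}
\[
c\,|x\cdot e|,\qquad c\in[0,1],\quad |e|=1 .
\]
Every slope occurs: $c=0$ for the exterior of a ball, $c=1$ for the double hairpin \cite{HHP}, and $c\in(0,1)$ for the periodic planar solutions of Baker, Saffman and Sheffield \cite{BSS}. All wedges have the same Weiss energy, so the monotonicity formula does not prevent the slope from oscillating. Moreover, a solution close to a wedge is not a graph over it. Its free boundary is a thin wall which may contain any number of holes and necks, at many different scales. Our main result settles the question in dimension three.

\begin{theorem}\label{t:main}
Let $u$ be an entire classical solution of \eqref{e:fb} in $\R^3$. Then $u(rx)/r$ converges locally uniformly as $r\to\infty$. The limit is a regular cone or a wedge.
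\end{theorem}

Wedge blow-downs are the central difficulty in the classification of stable solutions \cite{CFFS}. For solutions of finite Morse index in $\R^3$, Fern\'andez-Real, Florit-Simon and Serra \cite{FFS} obtained a full expansion at infinity. In both works stability is used to separate the wall into smooth sheets. No such separation holds in the setting of Theorem \ref{t:main}. At finite points, wedges were studied by Kriventsov and Weiss \cite{KW}. There the Weiss energy lies above that of the wedge, which gives a monotone frequency. At infinity the inequality is reversed.

The proof singles out one slope. Let $c_*\approx0.5187$ be the unique $c\in(0,1)$ such that
\begin{equation}\label{e:cstar}
(1+\lambda)\log(1-\lambda^2)=2\lambda\log\lambda,\qquad \lambda=\frac{1-c^2}{1+c^2}.
\end{equation}
Hines, Kolesar and McGrath \cite{HKM} constructed regular cones in $\R^3$ with arbitrarily many boundary components, so the space of regular cones is not compact. By Lemma \ref{l:limits} below, compactness can only be lost through convergence to a wedge. Our second result identifies the possible limits.

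\begin{theorem}\label{t:cones}
If a sequence of regular cones in $\R^3$ converges locally uniformly to a wedge of slope $c$, then $c\in\{0,c_*,1\}$.
\end{theorem}

We do not prove that $c_*$ is attained in Theorem \ref{t:cones}. We also do not know whether Theorem \ref{t:main} holds for $d\ge4$, or for solutions with singular free boundary points.

\subsection{Sketch of the proofs and comparison with minimal surfaces}
If one blow-down is a regular cone, we use the method of Simon \cite{S}, as \cite{CV} does for blow-ups. The new part of the paper concerns wedges.

We first show that a solution which is close to wedges over a range of scales is almost even with respect to one plane, with an error that decays geometrically. The usual moving plane method \cite{Se} cannot be started, because the wall need not lie in a slab. We move spheres instead. The Kelvin transform turns a solution into a strict subsolution, and the spheres act as test functions for a Neumann problem.

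Suppose the plane is $\{x_d=0\}$. The slope is then driven by two positive measures,
\begin{equation}\label{e:MN}
N:=u\,\mathcal H^{d-1}|_{\{x_d=0\}},\qquad M:=x_d\,\Delta u|_{\{x_d>0\}},\qquad \rho:=M+N .
\end{equation}
In $\R^3$, the change of slope between two scales is essentially $\frac1{2\pi}\int|x|^{-3}\,d(M-N)$. We cannot show that this integral converges absolutely. We show instead that it has a sign.

To do so we zoom in at $\rho$-typical points of the wall until its structure becomes visible. The Weiss formula makes the limit invariant in the radial direction, so it is a planar solution. A stopping time argument shows that the slope hardly changes during the zoom. For planar solutions of slope $c$, the average of $M-N$ has the sign of $c-c_*$. Hence at large scales the slope can cross any interval in $(0,1)\setminus\{c_*\}$ in one direction only, and so it converges.

The planar solutions correspond to minimal surfaces in $\R^3$ with the area growth of two planes, by work of Traizet \cite{T}. Those were classified by Meeks and Wolf \cite{MW} under a symmetry assumption, and recently by Bi \cite{B} in general. We need only a weak form of this classification and claim no novelty for it. We give a direct proof, which does not use these results.

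\subsection{Organization of the paper}
Section \ref{s:prelim} describes the possible blow-downs and treats regular cones. Section \ref{s:sym} proves approximate symmetry, and Section \ref{s:planar} studies planar solutions. Section \ref{s:drift} contains the estimate for the slope and the proofs of both theorems.

\section{Some properties of blow-downs}\label{s:prelim}

Entire classical solutions satisfy $|\nabla u|\le1$; see \cite[Appendix A]{KaW} and \cite{CFFS}. So do regular cones, since $|\nabla U|^2$ is subharmonic and $0$-homogeneous.

We call $(u,\chi)$ a \emph{limit solution} if it is the limit of $(u_j,1_{\{u_j>0\}})$, locally uniformly and in $L^1_{\rm loc}$ respectively, where $u_j$ is classical in $B_j$ and $|\nabla u_j|\le1$. We use the following standard facts \cite{W,KW}. Every locally bounded sequence $u_j$ of this kind has a convergent subsequence, and the convergence is strong in $H^1_{\rm loc}$. The class of limit solutions is closed under rescalings, rigid motions and limits. Limit solutions are harmonic where positive, and they are stationary:
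\[
\operatorname{div}\big(2\nabla u\otimes\nabla u-(|\nabla u|^2+\chi)I\big)=0 .
\]
The Weiss energy
\[
W(x,r)=r^{-d}\int_{B_r(x)}(|\nabla u|^2+\chi)-r^{-d-1}\int_{\partial B_r(x)}u^2
\]
is nondecreasing in $r$ for every center $x$, and
\begin{equation}\label{e:weiss}
\partial_rW(0,r)=2r^{-d-2}\int_{\partial B_r}X^2,\qquad X:=x\cdot\nabla u-u .
\end{equation}
Thus blow-downs, and blow-ups at zeros of $u$, are homogeneous. For homogeneous $u$ we have $W(0,r)=|\{\chi=1\}\cap B_1|$. We write $\omega_d=|B_1|$.

\begin{lemma}\label{l:limits}
Let $(u,\chi)$ be a limit solution.
\begin{enumerate}
\item We have $W\le\omega_d$. If $W(x,0+)=\omega_d$ for some $x$, then $u$ is a translate of a wedge.
\item If $u$ is homogeneous and depends on at most two variables, then either $\chi\equiv0$, or $u=(x\cdot e)_+$ and $\chi=1_{\{u>0\}}$, or $u$ is a wedge and $\chi\equiv1$.
\item Suppose that $u$ is not a translate of a wedge, and that every point of $\partial\{u>0\}$ in an open set $O$ has a blow-up depending on at most two variables. Then $u$ is classical in $O$, and the functions $u_j$ and their free boundaries converge smoothly in $O$.
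\end{enumerate}
\end{lemma}

\begin{proof}
(1) The bound follows by blowing down. If $W(x,0+)=\omega_d$, then $u$ is homogeneous about $x$ and $\chi\equiv1$. Hence $W(y,0+)=\omega_d$ at every zero $y$, and $u$ is homogeneous about each of its zeros. So $\{u=0\}$ is an affine subspace along which $u$ is invariant. A subspace of codimension at least two would be removable, contradicting the minimum principle. If it is a hyperplane, stationarity makes the two slopes equal.

(2) The components of $\{u>0\}$ are half-spaces. By stationarity, $\chi$ is locally constant in the interior of $\{u=0\}$, and $|\nabla u|^2-\chi$ has no jump across a hyperplane.

(3) At a free boundary point $x$ of $u_j$ we have $\omega_d/2\le W(x,r)\le2r^{-d}|\{u_j>0\}\cap B_r(x)|$. By (1), $\chi=0$ in the interior of $\{u=0\}$. Hence the free boundaries of $u_j$ accumulate exactly on $\partial\{u>0\}$. By (1), (2) and the density bound, the given blow-ups are half-space solutions. The density bound also shows that $u_j$ is flat at a small fixed scale around each such point. We conclude by the flatness theorem \cite{AC,DS} and higher regularity \cite{KN}.
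\end{proof}

Let $u$ be an entire classical solution in $\R^3$. If $W(0,\infty)=\omega_3$, all its blow-downs are wedges. Otherwise they are all regular cones, because a blow-up of a homogeneous function at a point $x\neq0$ is invariant in the direction $x$. The second case is covered by the next proposition. Its two ingredients, a \L ojasiewicz inequality and the control of the gradient by $X$, are those used for blow-ups in \cite{CV}.

\begin{proposition}\label{p:regular}
If one blow-down of an entire classical solution $u$ in $\R^3$ is a regular cone $U$, then $u_r\to U$ as $r\to\infty$.
\end{proposition}

\begin{proof}
\step1 We show that there are $\gamma\in(\frac12,1]$ and $C$ such that, whenever an entire classical solution $u$ is smoothly close to $U$ in $A=B_2\setminus B_{1/2}$,
\begin{equation}\label{e:loj}
|W_u(0,1)-W_U(0,1)|\le C\Big(\int_AX^2\Big)^\gamma .
\end{equation}
Let $\Sigma=\{U>0\}\cap\mathbb S^2$, and let $\nabla$ and $\Delta$ be the spherical operators in this step. For small $w\in C^{2,\alpha}(\overline\Sigma)$ define $\Psi_w$, and a function $\phi_w$ on $\Psi_w(\Sigma)$, by
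\[
\Psi_w(\theta)=\frac{\theta-w\nabla U}{|\theta-w\nabla U|},\qquad \phi_w\circ\Psi_w=U+(1-|\nabla U|^2)w .
\]
Then $\phi_w$ vanishes on the boundary of its domain, and its derivative with respect to $w$ at $w=0$ is the identity. By the implicit function theorem, $u|_{\mathbb S^2}=\phi_w$ for some small $w$.

The functional $\mathcal E(w)=\int_{\Psi_w(\Sigma)}(|\nabla\phi_w|^2-2\phi_w^2+1)$ has an analytic gradient $\mathcal M$ with values in $\mathcal Y=C^\alpha(\overline\Sigma)\times C^{1,\alpha}(\partial\Sigma)$. Up to smooth factors, its components are $(\Delta\phi_w+2\phi_w)\circ\Psi_w$ and $(1-|\nabla\phi_w|^2)\circ\Psi_w$. The derivative $\mathcal M'(0)$ is the operator $\Delta+2$ with a Robin condition, which is Fredholm of index zero. For an analytic gradient map with this property, the \L ojasiewicz--Simon inequality \cite[Theorem 2]{FM} gives $\theta_0\in[\frac12,1)$ such that $|\mathcal E(w)-\mathcal E(0)|^{\theta_0}\le C\|\mathcal M(w)\|_{\mathcal Y}$ near $0$.

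For $\phi=u|_{\mathbb S^2}$, equation \eqref{e:fb} gives $\Delta\phi+2\phi=-\partial_rX-2X$ in the interior and $1-|\nabla\phi|^2=X^2$ on the boundary. Now $X$ is harmonic in $\Omega$, and $\partial_\nu X=u_{\nu\nu}X$ on $\partial\Omega$, where $\nu$ is the inner normal. Linear estimates for this Robin problem give $\|\mathcal M(w)\|_{\mathcal Y}\le C\|X\|_{L^2(A)}$. Finally, $3W_u(0,1)=\mathcal E(w)-\int_{\mathbb S^2}X^2$ by stationarity \cite{W}. This proves \eqref{e:loj} with $\gamma=1/(2\theta_0)$.

\step2 By compactness and Lemma \ref{l:limits}(3), there is $\delta>0$ such that \eqref{e:loj} applies to $u_{2r}$ whenever $r$ is large and $\|u_r-U\|_{L^2(\mathbb S^2)}\le\delta$. Choose a large $r_0$ at which this norm is less than $\delta/2$. Put $r_k=4^kr_0$, $w_k=W(0,\infty)-W(0,r_k)$ and $D_k=w_k-w_{k+1}$.

As long as the norm at $r_k$ is at most $\delta$, \eqref{e:loj} gives $w_k\le CD_k^\gamma$. Hence $D_k^{1/2}\le C(w_k^{b}-w_{k+1}^{b})$ with $b=1-\frac1{2\gamma}>0$. By \eqref{e:weiss}, $u_r$ moves by at most $CD_k^{1/2}$ in $L^2(\mathbb S^2)$ for $r\in[r_k,r_{k+1}]$. The total displacement is therefore at most $Cw_0^b$, which is less than $\delta/2$ for large $r_0$. So the estimates hold for all $k$, and $u_r$ converges.
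\end{proof}

\section{Approximate symmetry of solutions close to wedges}\label{s:sym}

In this section $d\ge2$ and $c_0\in(0,1]$ are fixed. We write $x=(x',x_d)$ and $u^*(x)=u(x',-x_d)$, and $\sigma_\Pi$ denotes the reflection in a hyperplane $\Pi$.

\begin{proposition}\label{p:sym}
There are $\eta_0,C>0$, depending on $d$ and $c_0$, with the following property. Let $u$ be an entire classical solution and let $\eta\le\eta_0$. Suppose that for each $r\in[R_1,R_2]$ there are $c_r\in[c_0,1]$ and a unit vector $e_r$ with
\[
\sup_{B_r}\big|u-c_r|x\cdot e_r|\big|\le\eta r .
\]
Then there is a hyperplane $\Pi$ such that, for all $r\in[R_1,R_2]$, $\Pi$ is $C\eta r$-close to $e_r^\perp$ in $B_r$ and
\[
\sup_{B_r}|u-u\circ\sigma_\Pi|\le C\eta\,r\,(r/R_2)^{1/2}.
\]
\end{proposition}

The proof is by compactness. Consider entire classical solutions $u_j$ and numbers $\e_j,\eta_j\to0$, $R_j\to\infty$ with $\e_jR_j/\eta_j\to\infty$. We allow $R_j=\infty$. Assume that for $1\le r\le R_j$,
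\begin{equation}\label{e:setting}
\sup_{B_r}\big|u_j-c_{j,r}|x_d|\big|\le\eta_jr,\quad c_{j,r}\in[c_0,1],\qquad \sup_{B_r}|u_j-u_j^*|\le C\e_jr^{3/2}.
\end{equation}
Along a subsequence, $c_{j,1}\to c$ and $(u_j^*-u_j)/(2c\e_j)\to\varphi$ locally uniformly in $\{x_d>0\}$. The function $\varphi$ is harmonic and $|\varphi|\le C(1+|x|)^{3/2}$. We usually drop the index $j$.

Given $p_0\in\R$, $b\in\R^{d-1}$ and $k>0$, set
\[
p(x)=p_0+b\cdot x'+k\big(|x'|^2-(d-1)x_d^2\big),\qquad q_\lambda(x)=x_d-\lambda-\e(b\cdot x'+k|x|^2).
\]
The sets $\{q_\lambda>0\}$ are concentric balls with center $P$, radius $\varrho_\lambda$ and boundary $S_\lambda$. The inversion in $S_\lambda$ and the Kelvin transform are
\begin{equation}\label{e:kelvin}
x^\lambda=x-\frac{2q_\lambda\nabla q_\lambda}{|\nabla q_\lambda|^2},\qquad u^\lambda(x)=\mathsf m^{d-2}u(x^\lambda),\qquad \mathsf m^2=\frac{\varrho_\lambda^2}{|x-P|^2}=1+\frac{4\e kq_\lambda}{|\nabla q_\lambda|^2}.
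\end{equation}
The function $u^\lambda$ is subharmonic, and harmonic where positive. On its free boundary $|\nabla u^\lambda|=\mathsf m^d$, which exceeds $1$ inside the ball.

If $\lambda=O(\e)$, then locally uniformly in $\{x_d>0\}$ we have
\[
(x^\lambda)_d=-x_d+2\lambda+2\e(b\cdot x'+k|x'|^2-kx_d^2)+O(\e^2),\qquad (x^\lambda)'=x'+O(\e).
\]
Also $\nabla u\to-ce_d$ locally uniformly in $\{x_d<0\}$. Therefore
\begin{equation}\label{e:expansion}
u-u^\lambda=2c\e\,(p-\varphi+\lambda/\e-p_0)+o(\e)\quad\text{locally uniformly in }\{x_d>0\}.
\end{equation}

\begin{lemma}\label{l:spheres}
Suppose that $p>\varphi$ on $\{x_d=Y\}$ for some $Y>0$, and let $\lambda_0=\e p_0$. Then for each $L$ and all large $j$,
\[
u\ge u^{\lambda_0}\quad\text{in }\{q_{\lambda_0}>0,\ |x'|<L,\ x_d<Y\}.
\]
In particular $\varphi\le p$ in $\{0<x_d<Y\}$.
\end{lemma}

\begin{proof}
We may take $L$ large. Choose $\tau=\tau_j\to0$ with $\e/\tau\to0$, $\eta/\tau\to0$ and $\tau/(\e R)\to0$. For $\lambda\ge\lambda_0$ set
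\[
O=\{|x'|<L,\ x_d<Y\}\cup\{x_d<\tau|x'|\},\qquad D_\lambda=O\cap\{q_\lambda>0\},\qquad w_\lambda=u-u^\lambda .
\]
On $\overline O\cap\{q_\lambda\ge0\}$ we have $|x|\le C\tau/\e=o(R)$, so \eqref{e:setting} applies at all the scales used below. We also define, on $\overline\Omega$,
\[
F=2(P-x)\cdot\nabla u-(d-2)u .
\]
On $S_\lambda\cap\Omega$, the inward normal derivative of $w_\lambda$ is $F/\varrho_\lambda$.

\step1 We show, for large $j$ and all $\lambda\ge\lambda_0$, that $w_\lambda>0$ on $\partial O\cap\{q_\lambda>0\}$ and $F>0$ on $\partial O\cap S_\lambda$.

Let $x\in\partial O$ with $q:=q_\lambda(x)\ge0$. Then $\eta(1+|x|)=o(x_d)$. By \eqref{e:setting} and interior estimates, $u>0$ and $\nabla u=c_re_d+o(1)$ in the ball of radius $0.9x_d$ about $x$, where $r=\max(1,4|x|)$. Since $2(P-x)=\nabla q_\lambda/(\e k)$, this gives $F(x)>0$. We also get
\begin{equation}\label{e:mono}
u(x)-u(z)\ge\tfrac{c_0}4(x_d-z_d)\qquad\text{if }0\le z_d\le x_d\text{ and }|x'-z'|\le x_d-z_d .
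\end{equation}
Indeed, we use the gradient estimate if $z_d\ge x_d/2$, and \eqref{e:setting} otherwise.

Now let $q>0$, and put $s=x_d-q=\lambda+\e(b\cdot x'+k|x|^2)$. Suppose first that, for a large constant $K$,
\begin{equation}\label{e:margin}
s\ge K\e(1+|x|)^{3/2}\quad\text{and}\quad s\ge K\e(1+|x|)x_d .
\end{equation}
Then $E:=\e(1+|x|)q\le\min(q,s)/K$ for large $j$. By \eqref{e:kelvin}, the point $y=x^\lambda$ is within $CE$ of $(x',s-q)$, and $u^\lambda(x)\le u(y)+CE$. The point $z=(y',|y_d|)$ satisfies $x_d-z_d=2\min(q,s)+O(E)$ and $|x'-z'|\le CE$. If $y_d<0$, then $s\le2q$, and \eqref{e:setting} gives $u(y)\le u(z)+Cs/K$. So \eqref{e:mono} yields $w_\lambda(x)\ge\frac{c_0}8\min(q,s)>0$, once $K$ is large.

If $L$ is large, \eqref{e:margin} holds on $\partial O\cap\{|x'|\ge L\}$, because there $s\ge\e k|x|^2/2$ and $x_d\le\max(Y,\tau|x|)$. The rest of $\partial O$ is the disc $\{|x'|\le L,\ x_d=Y\}$. There \eqref{e:margin} holds when $\lambda/\e$ exceeds a large constant. For the remaining $\lambda$ we use \eqref{e:expansion} and the assumption $p>\varphi$.

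\step2 We slide the spheres. For large $\lambda$ the set $D_\lambda$ is empty. Let $\mu\ge\lambda_0$ be the least number such that $w_\lambda\ge0$ in $D_\lambda$ for all $\lambda\ge\mu$, and suppose that $\mu>\lambda_0$. Then there are $\lambda_n\uparrow\mu$ and $x_n\in D_{\lambda_n}$ with $w_{\lambda_n}(x_n)<0$ and $x_n\to\bar x$.

The closure of $\{u^\mu>0\}$ does not meet $\partial\Omega\cap D_\mu$. Indeed, at a common point $u\ge u^\mu$ would both vanish, while $|\nabla u|\le1<|\nabla u^\mu|$.

Next, $w_\mu>0$ in $\Omega\cap D_\mu$. It is superharmonic there, so otherwise it vanishes on a component. By Step 1 and the previous paragraph, the boundary of that component lies in $S_\mu$. The component is then the whole ball, which is impossible.

These two facts and Step 1 show that $\bar x\in S_\mu\cap\overline\Omega$. We have $F(\bar x)\le0$. Otherwise $|x-P|^{(d-2)/2}u$ would be nonincreasing along rays from $P$ near $\bar x$, and this means $w_{\lambda_n}(x_n)\ge0$. So $\bar x\in O$ by Step 1, and $\bar x\in\partial\Omega$ by Hopf's lemma.

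Let $\nu=\nabla u(\bar x)$. If $(P-\bar x)\cdot\nu<0$, then $u=0<u^\mu$ on the segment from $\bar x$ to $P$, near $\bar x$. This contradicts $w_\mu\ge0$. Hence $\nu$ is tangent to $S_\mu$ and $F(\bar x)=0$. The Bernoulli condition makes $D^2u\,\nu$ parallel to $\nu$, so
\[
\partial_\nu F(\bar x)=-2+2(P-\bar x)\cdot D^2u\,\nu-(d-2)=-d<0 .
\]
Thus $F<0$ somewhere on $S_\mu\cap\Omega\cap O$, which again contradicts $w_\mu\ge0$. So $\mu=\lambda_0$. The last assertion of the lemma follows from \eqref{e:expansion}.
\end{proof}

\begin{lemma}\label{l:improve}
There is an affine function $\ell$ on $\R^{d-1}$ such that the hyperplanes $\Pi_j=\{x_d=\e_j\ell(x')\}$ satisfy $\sup_{B_{5/4}}|u_j-u_j\circ\sigma_{\Pi_j}|=o(\e_j)$.
\end{lemma}

\begin{proof}
Let $\bar\varphi$ be the upper semicontinuous envelope of $\varphi(x',|x_d|)$, and let $\delta>0$. Suppose that a smooth function touches $\bar\varphi+\delta|x_d|$ from above at $z=(z',0)$. Taking its even part, we find $b$ and $k_0$ with
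\[
\varphi(x)\le\bar\varphi(z)+b\cdot(x'-z')+k_0|x-z|^2-\delta x_d\qquad\text{for $x$ near $z$ with }x_d>0 .
\]
Let
\[
p=\bar\varphi(z)-\iota+b\cdot(x'-z')+k\big(|x'-z'|^2-(d-1)x_d^2\big).
\]
Since $\varphi$ grows subquadratically, we can take $k$ large, then $Y$ small, and then $\iota>0$ small, so that $p>\varphi$ on $\{x_d=Y\}$. Lemma \ref{l:spheres} gives $\bar\varphi(z)\le\bar\varphi(z)-\iota$, a contradiction.

So $\bar\varphi+\delta|x_d|$ is subharmonic in the viscosity sense, and hence so is $\bar\varphi$. Replacing $u$ by $u^*$ replaces $\varphi$ by $-\varphi$. Therefore the even extension of $\varphi$ is harmonic in $\R^d$. By Liouville's theorem, $\varphi=\ell(x')$ with $\ell$ affine.

Now apply Lemma \ref{l:spheres} with $Y=2$ and $p=\ell+\iota+\frac{\iota}{4d}(|x'|^2-(d-1)x_d^2)$. In $B_{3/2}$, the sphere and its inversion differ from $\Pi_j$ and $\sigma_{\Pi_j}$ by $O(\iota\e)$. Since $u$ is Lipschitz, $u\ge u\circ\sigma_{\Pi_j}-C\iota\e$ in the part of $B_{3/2}$ above $\Pi_j$. The same argument for $u^*$ gives the opposite bound, and $\iota$ is arbitrary.
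\end{proof}

\begin{proof}[Proof of Proposition \ref{p:sym}]
Call a hyperplane admissible at scale $r$ if, in $B_r$, it is a graph over $e_r^\perp$ of height at most $r/100$. Let $a(r)$ be the minimum of $r^{-1}\sup_{B_r}|u-u\circ\sigma_\Pi|$ over admissible $\Pi$, attained by $\Pi_r$. Then $a(r)\le2\eta$, and comparison with the wedge shows that $\Pi_r$ is $C\eta r$-close to $e_r^\perp$ in $B_r$.

In $B_{r/2}$, at distance at least $r/20$ from $e_r^\perp$, we have $\nabla u=\pm c_re_r+O(\eta)$. Comparing $u\circ\sigma_{\Pi_r}$ with $u\circ\sigma_{\Pi_{r'}}$ there gives
\begin{equation}\label{e:chain}
\Pi_r\text{ and }\Pi_{r'}\text{ are }C(a(r)+a(r'))\,r\text{-close in }B_r,\qquad r\le r'\le2r .
\end{equation}
By summing \eqref{e:chain} over dyadic scales, it suffices to prove
\[
\Theta:=\sup_{R_1\le r\le R_2}a(r)(R_2/r)^{1/2}\le C\eta,
\]
and to take $\Pi=\Pi_{R_1}$.

Suppose instead that there are examples with $\eta\le1/j$ and $\Theta\ge j\eta$. As in \cite[Section 2]{FFS}, we rescale so that half of the supremum is reached at $r=1$. With $\e=a(1)$ we then have $\e\ge\frac j2\eta R_2^{-1/2}$, and $a(r)\le2\e r^{1/2}$ for $1\le r\le R_2$. Put $\Lambda=\min(j/2,\eta^{-1/2})$ and $R=(\Lambda\eta/\e)^2$, so that $\Lambda^2/4\le R\le R_2$.

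By \eqref{e:chain}, $\Pi_1$ and $\Pi_r$ are $C\e r^{3/2}$-close in $B_r$. Choose coordinates with $\Pi_1=\{x_d=0\}$, moving the origin by $O(\eta)$. Then \eqref{e:setting} holds with $\e_j=\e$, $R_j=R/2$ and $\eta_j=C\Lambda\eta=C\e R^{1/2}\to0$. Lemma \ref{l:improve} gives $a(1)=o(\e)$, a contradiction.
\end{proof}

\begin{corollary}\label{c:sym}
\begin{enumerate}
\item If all blow-downs of an entire classical solution $u$ are wedges of slope at least $c_0$, then $u$ is even with respect to a hyperplane $\Pi$, and all these wedges vanish on the hyperplane through $0$ parallel to $\Pi$.
\item If in addition $\Pi=\{x_d=0\}$, then $\partial_du\ge0$ in $\{x_d>0\}$.
\item A regular cone which is sufficiently close in $B_1$ to a wedge $c|x_d|$ with $c\ge c_0$ is even with respect to a hyperplane through $0$ close to $\{x_d=0\}$.
\end{enumerate}
\end{corollary}

\begin{proof}
For (1), let $R_2\to\infty$ in the previous proof. Then $a(r)=0$ for large $r$, and the planes $\Pi_r$ coincide by \eqref{e:chain}.

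For (2), fix $h>0$ and $r_j\to\infty$. Apply Lemma \ref{l:spheres} to $u_{r_j}$ with $\e_j=h/r_j$, $R_j=\infty$, $\varphi=0$, $Y=1$, $p_0=1$, $b=0$ and $k=1/d$. In the original variables the spheres converge to $\{x_d=h\}$. So $u(x)\ge u(x',2h-x_d)$ for $x_d>h$, and (2) follows.

For (3), suppose that there are counterexamples $u_j$ converging to a wedge. Let $\e_j>0$ be the least value of $\sup_{B_1}|u_j-u_j\circ\sigma_\Pi|$ over admissible hyperplanes through $0$, and rotate the best one to $\{x_d=0\}$. Then \eqref{e:setting} holds with $R_j=\infty$, and $\varphi$ is one-homogeneous.

Lemma \ref{l:spheres} remains valid when $p_0>0$. In that case the vertex lies outside all the balls. It matters only if it is the inversion of a point of $\partial\Omega\cap D_\mu$. But then $u\ge u^\mu$ would force the positivity set of the cone into a half-space, which is false.

In the proof of Lemma \ref{l:improve}, the test polynomials at points $z\ne0$ have $p_0>0$ when $k$ is large. So the even extension of $\varphi$ is harmonic away from $0$, and hence linear. The last test polynomial in that proof has $p_0=\iota>0$. Thus the lemma holds with $0\in\Pi_j$, contradicting the choice of $\e_j$.
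\end{proof}

\section{Planar solutions asymptotic to wedges}\label{s:planar}

We use coordinates $z=x+iy$ in the plane. The measures $M$ and $N$ are defined in \eqref{e:MN}.

\begin{proposition}\label{p:planar}
There is a continuous function $\beta$ on $(0,1)$, with the same sign as $c-c_*$, for which the following holds. Let $v$ be an entire classical solution in $\R^2$ which is even in $y$. Suppose that all its blow-downs are wedges $c|y|$, with slopes in a compact subset of $(0,1)$. Then the slope $c$ is unique, and there are $\bar M,\bar N>0$ with
\[
\frac{M(I\times\R)}{|I|}\to\bar M,\qquad\frac{N(I\times\R)}{|I|}\to\bar N,\qquad\frac{\bar M-\bar N}{\bar M+\bar N}=\beta(c).
\]
The limits are uniform over intervals $I$ as $|I|\to\infty$.
\end{proposition}

\begin{proof}
\step1 We introduce conformal coordinates, as in \cite{T}. By Corollary \ref{c:sym}, $\Omega^+=\{v>0,\ y>0\}$ is an epigraph. Its boundary is a proper curve made of segments of the axis, which we call \emph{gaps}, and pieces of the free boundary, which we call \emph{holes}. Both are called \emph{arcs}. By the strong maximum principle, $|\nabla v|<1$ in $\{v>0\}$ and $v_y>0$ in $\Omega^+$. So $G=v_y+iv_x$ is holomorphic with values in the right half-disc, and
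\[
G=\tan(\omega/2),\qquad0<\operatorname{Re}\omega<\pi/2 .
\]
On gaps $\operatorname{Re}\omega=0$, and on holes $\operatorname{Re}\omega=\pi/2$.

Define $\zeta=s+it$ by $d\zeta=(1+G^2)\,dz$. This form is real along $\partial\Omega^+$, so we may take $t=0$ there. Since $\partial_yt=\operatorname{Re}(1+G^2)>0$, we have $t>0$ in $\Omega^+$. A positive harmonic function on a half-plane which vanishes on the boundary is linear. Composing with a Riemann map, we see that $\zeta$ maps $\Omega^+$ conformally onto $\{t>0\}$, and is a homeomorphism of the closures.

From now on we regard all functions as functions of $\zeta$. The function $R=e^{2i\omega}$ maps the upper half-plane into itself and extends by reflection to a real meromorphic function. So it is strictly increasing on $\R$ between its poles. It is positive on gaps and negative on holes, and it maps each bounded arc bijectively onto a half-line.

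Put $V=2v$ and $Y=2y-t$. Then
\begin{equation}\label{e:VY}
dV=\operatorname{Im}(\sin\omega\,d\zeta),\qquad dY=\operatorname{Im}(\cos\omega\,d\zeta).
\end{equation}
Both functions are positive, harmonic and increasing in $t$. On holes $V=Y_t=0$, and on gaps $Y=V_t=0$.

\step2 We prove uniform bounds. By the Herglotz representation, $V=a_1t+V_0$ and $Y=a_2t+Y_0$, where $V_0$ and $Y_0$ are the Poisson integrals of the boundary values. Harnack's inequality gives
\[
|\sin\omega-a_1|=|\nabla V_0|\le V_0/t,\qquad|\cos\omega-a_2|=|\nabla Y_0|\le Y_0/t .
\]
Along vertical lines the right sides tend to $0$. So $a_1=\sin\alpha$ and $a_2=\cos\alpha$ for some $\alpha$, and $c:=\tan(\alpha/2)$ is the slope of a blow-down. In particular $0<\alpha<\pi/2$.

Let $h=a_1V_0+a_2Y_0$. It is positive, since $v$ is not a wedge. The identity $\sin^2\omega+\cos^2\omega=1$ gives
\[
|\nabla h|=\tfrac12\big|(\sin\omega-a_1)^2+(\cos\omega-a_2)^2\big|\le Ch^2/t^2 .
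\]
Thus $|\nabla(1/h)|\le C/t^2$, and $1/h$ is within $C/t$ of a constant, uniformly in $s$. This constant is not zero, because $h=o(t)$ along vertical lines. So $h\to h_\infty\in(0,\infty)$ and $\omega\to\alpha$, uniformly as $t\to\infty$. It follows that $V_0$ and $Y_0$ are bounded. Since $2(v-cy)=V_0-cY_0$, the function $v-c|y|$ is bounded, and the slope is unique.

The arcs have bounded length. Indeed, $V\ge a_1t$ extends evenly and harmonically across a gap. If the gap contains an interval of length $L$, Harnack's inequality gives $V\ge L/C$ on the middle half of that interval. So $L\le C$. For holes we use $Y$ in the same way.

Next, no limit of horizontal translates of $v$ is a wedge. Such a wedge would be $c|y|$, and the translated maps $\zeta$ would converge to $(1+c^2)z$. The boundary values of $V$ and $Y$ would then tend to zero locally uniformly, and so would $h$. This contradicts the uniform convergence $h\to h_\infty$.

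By Lemma \ref{l:limits}(3), every limit of translates is therefore classical, and the convergence is smooth. The limit satisfies the hypotheses of the proposition, with the same $\alpha$ and $h_\infty$. The maps $\zeta$ and their inverses converge locally uniformly up to the boundary. Hence the functions $R$ converge locally uniformly in $\mathbb C$, in the spherical metric. We refer to this as \emph{compactness}. In particular the lengths of the arcs are bounded below.

\step3 For $\theta\in(0,\pi/2)$ let
\[
B_\theta=\frac{R-e^{2i\theta}}{R-e^{-2i\theta}},\qquad f_\theta=\frac{B_\theta'}{iB_\theta}=\frac{2\sin2\theta\,R'}{R^2-2R\cos2\theta+1}.
\]
On $\R$ we have $|B_\theta|=1$, and $f_\theta$ lies between two positive constants by compactness. We claim that \emph{if $f_\theta$ is monotone on an arc, then it is constant.}

On an arc, $\sigma=\operatorname{Im}\omega=-\frac12\log|R|$ runs monotonically through $\R$. Since $V$ and $Y$ vanish at both endpoints, \eqref{e:VY} gives $\int\sinh\sigma\,ds=0$ over the arc. Moreover
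\[
f_\theta\,ds=\frac{2\sin2\theta\,|d\sigma|}{\cosh2\sigma\mp\cos2\theta}
\]
is even in $\sigma$, so $\int\sinh\sigma\,f_\theta\,ds=0$ as well. Let $s_0$ be the point of the arc where $\sigma=0$. Then $\int\sinh\sigma\,(f_\theta-f_\theta(s_0))\,ds=0$. If $f_\theta$ is monotone, the integrand has one sign. The claim follows by analyticity.

\step4 Fix $\theta\neq\alpha$ and write $f=f_\theta$, $B=B_\theta$. We show that all but finitely many arcs contain exactly one local extremum of $f|_\R$, and that only finitely many endpoints of arcs are extrema.

As $t\to\infty$, $B$ tends uniformly to a nonzero constant and $f$ tends uniformly to $0$. So $f$ is not constant, and the zeros of $B$ lie in a strip $\{0<t<H\}$. Let $n(L)$ be the number of holes in $[-L,L]$. The argument of $B$ increases by $2\pi$ over a gap followed by a hole. By compactness, each unit interval contains the foot of a vertical line on which $|f|\le C$. The argument principle shows that $B$ has at most $n(L)+C$ zeros with $|s|\le L$.

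We now assign a zero of $B$ to each local maximum of $f|_\R$. From such a maximum, a curve on which $f$ is real and increasing enters the upper half-plane. At each critical point of $f$ in $\{t>0\}$, fix a bijection between the incoming and outgoing curves of this kind, and use it to continue. Paths from different maxima then share no edge.

Let $\psi=-\log|B|$, so that $d\psi=\operatorname{Im}(f\,d\zeta)$. Along a path,
\[
d(\psi-tf)=-t\,df<0 .
\]
Since $\psi-tf=0$ on $\R$, the path never returns to $\R$. It stays in a fixed strip, because $f\ge\inf_\R f>0$ on it.

The paths have uniformly bounded diameter. Otherwise, by monotonicity of $f$, we could find subpaths of diameter one on which the spherical oscillation of $f$ tends to zero. By compactness, $f_\theta$ would be constant for some limit of translates, which is impossible. Hence each path ends at a pole of $f$, that is, at a zero of $B$. The poles of $f$ are simple, so different paths end at different poles.

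Thus $f$ has at most $n(L)+C$ local maxima in $[-L,L]$, and at most $2n(L)+C$ local extrema. By Step 3, each of the $2n(L)+O(1)$ open arcs contains one. This proves the assertion.

\step5 We show that $f_\alpha$ is constant for every limit of translates $v(\cdot+x_n,\cdot)$ with $|x_n|\to\infty$.

Say that a gap has type $+$ for $\theta$ if $f_\theta$ is first nondecreasing and then nonincreasing on it. Define type $-$ in the opposite way. Both conditions are preserved in limits. If a gap has both types, then $f_\theta$ is monotone on it, and hence constant. By Step 4, for $\theta\ne\alpha$ all but finitely many gaps have one of the two types.

The ratio $f_\theta/f_{\pi/4}$ equals $\sin2\theta$ at the endpoints of arcs, $\cot\theta$ where $R=1$, and $\tan\theta$ where $R=-1$. So for $\theta$ near $0$, all but finitely many gaps have type $+$. For $\theta$ near $\pi/2$, the extremum in all but finitely many holes is a maximum. Since maxima and minima alternate, all but finitely many gaps then have type $-$.

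Let $\theta,\theta'$ range over a compact set not containing $\alpha$. By compactness there is $\delta>0$ such that no gap has type $+$ for $\theta$ and type $-$ for $\theta'$ when $|\theta-\theta'|\le\delta$. Moving in steps of size $\delta$, we see that for each $\theta<\alpha$ all but finitely many gaps have type $+$. Likewise, for each $\theta>\alpha$ all but finitely many have type $-$.

In a limit of translates with $|x_n|\to\infty$ there are no exceptional gaps. Letting $\theta\to\alpha$ from both sides, every gap has both types for $\theta=\alpha$. So $f_\alpha$ is a constant $a>0$.

\step6 We compute these limits. Up to translation, $B_\alpha=e^{ia\zeta}$. So the limit is a periodic solution, determined by $\alpha$ and $a$; it is the solution of \cite{BSS}. The number $a$ is determined by $\alpha$ and $h_\infty$, by scaling. Thus all the limits are translates of one periodic solution. This gives the uniform averages, where $\bar M$ and $\bar N$ are the mean densities of that solution.

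Scale so that $a=1$. Then $d\zeta=i\sin2\alpha\,d\omega/(\cos^2\omega-\cos^2\alpha)$, and \eqref{e:VY} gives
\[
t=\log\Big|\frac{\sin(\omega+\alpha)}{\sin(\omega-\alpha)}\Big|,\quad V=a_1\log\Big|\frac{\cos\omega+a_2}{\cos\omega-a_2}\Big|,\quad Y=a_2\log\Big|\frac{\sin\omega+a_1}{\sin\omega-a_1}\Big| .
\]
In particular $\beta(c):=(\bar M-\bar N)/(\bar M+\bar N)$ is a continuous function of $c$. As $\omega\to\alpha$ we find $V_0\to-2a_1\log a_1$ and $Y_0\to-2a_2\log a_2$.

Apply Green's identity to $v$ and $y$ over one period. With $\lambda=a_2=\frac{1-c^2}{1+c^2}$, it gives
\[
\bar N-\bar M=\lim_{y\to\infty}(v-cy)=c\lambda\Big(\log\lambda+\frac{1+\lambda}2\cdot\frac{-\log(1-\lambda^2)}{\lambda}\Big).
\]
The bracket is strictly increasing in $\lambda\in(0,1)$, from $-\infty$ to $+\infty$. Its zero is given by \eqref{e:cstar}. Since $\lambda$ decreases with $c$, the sign of $\beta(c)$ is that of $c-c_*$.
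\end{proof}

\section{The drift of the slope: Proofs of Theorems \ref{t:main} and \ref{t:cones}}\label{s:drift}

Now $d=3$. We identify $\{x_3=0\}$ with $\R^2$ and write $B'_s(z)$ for discs in it. For $z\in\R^2$ define the slope at scale $s$ by
\[
\kappa(z,s)=\frac3{2\pi s^4}\int_{\partial B_s(z)\cap\{x_3>0\}}u\,x_3 .
\]
It equals $c$ when $u=c|x_3|$. Green's identity for $u$ and $x_3$ on a half-ball gives
\begin{equation}\label{e:kappa}
\partial_s\kappa(z,s)=\frac3{2\pi s^4}(M-N)(B_s(z)).
\end{equation}

Fix a smooth radial function $g\ge0$, supported in $\{\frac12\le|x|\le2\}$, such that
\[
\sum_{k\in\mathbb Z}2^{-3k}g(2^{-k}x)=|x|^{-3}.
\]
Let $A=\{\frac14<|x|<4\}$. The following estimate is the core of the paper.

\begin{proposition}\label{p:key}
Let $J\subset(0,1)\setminus\{c_*\}$ be a compact interval, and let $\vartheta=\pm1$ be the sign of $c-c_*$ on $J$. There is $\beta_0>0$ such that for every $\delta>0$ there are $\e,K>0$ with the following property. Let $u$ be an entire classical solution or a regular cone in $\R^3$, with $\sup_{B_8}|u-c|x_3||\le\e$ for some $c\in J$. Then
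\[
\vartheta\int g\,d(M-N)\ge\beta_0\int g\,d\rho-\delta\rho(A)-K(D+a),
\]
where $D=\int_AX^2$ and $a=\sup_A|u-u^*|$.
\end{proposition}

\begin{proof}
Choose $\delta_0>0$ and a compact interval $J^+\subset(0,1)\setminus\{c_*\}$ containing the $2\delta_0$-neighborhood of $J$. Let $c_1=\min J^+$ and $\beta_0=\frac12\min_{J^+}|\beta|$. We will choose small constants $\eta$, then $\iota$, then $\e$.

In $B_8$ the support of $\rho$ lies in $\{x_3\le\e/c\}$. Since $\Delta u(B_4)\le C$, we have $\rho(B_4)\le C\e$. Let $\hat M,\hat N,\hat\rho$ be the vertical projections to $\R^2$ of the restrictions of $M,N,\rho$ to $A$. On the support of $\rho$ we have $g(x)=g(x',0)+O(\e)$. So it suffices to prove the estimate for the projected measures.

For $z$ in $\Gamma=\{\frac12\le|z|\le2\}\subset\R^2$ define
\[
m(z,s)=s^{-3}\hat\rho(B'_s(z)),\qquad s(z)=\sup\{s\in(0,\tfrac18]:m(z,s)\ge\eta\}.
\]
Then $s(z)\le(C\e/\eta)^{1/3}$. Also $s(z)>0$ for $\hat\rho$-a.e.\ $z$, because a Radon measure on $\R^2$ has positive lower two-dimensional density at almost all of its points. Call $z\in\Gamma$ \emph{good} if $s(z)>0$ and
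\begin{align}
&\int_{s(z)}^{1/8}m(z,s)\,\frac{ds}s\le\delta_0,\label{e:g1}\\
&\int_{B_s(z)}X^2\le\iota\,\hat\rho(B'_s(z))\quad\text{for all }s\le\tfrac18,\label{e:g2}\\
&\;a\le\iota\,s(z).\label{e:g3}
\end{align}

\step1 We show that the points of $\Gamma$ which are not good have $\hat\rho$-measure at most
\begin{equation}\label{e:bad}
C\eta\rho(A)/\delta_0+C(D+a)/\iota .
\end{equation}
The Besicovitch covering theorem bounds the measure of the set where \eqref{e:g2} fails by $CD/\iota$. If \eqref{e:g3} fails at $z$, then $\hat\rho(B'_s(z))\le\eta s^3$ for $s=a/\iota$. Covering these points by $Cs^{-2}$ such discs gives the bound $Ca/\iota$.

For \eqref{e:g1}, take any translate of the dyadic grid, and consider squares $Q$ of side $\ell(Q)\le1$. Put $m(Q)=\hat\rho(Q)/\ell(Q)^3$ and $E(Q)=m(Q)\hat\rho(Q)$. By the Cauchy--Schwarz inequality, the four children $Q'$ of $Q$ satisfy
\begin{equation}\label{e:children}
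\sum_{Q'}E(Q')\ge2E(Q).
\end{equation}
Call $Q$ light if $m\le8\eta$ for $Q$ and for all its ancestors. Let $\mathcal T$ be a finite family of light squares which contains the ancestors of its members. Let $\mathcal L$ be the family of children of members of $\mathcal T$ which are not in $\mathcal T$. The squares of $\mathcal L$ are disjoint and have $m\le64\eta$. Summing \eqref{e:children} over $\mathcal T$ gives
\[
\sum_{\mathcal T}E\le\sum_{\mathcal L}E\le64\eta\rho(A).
\]
For small $\e$, every square $Q\ni z$ with $\ell(Q)\ge s(z)$ is light, since $Q\subset B'_{2\ell(Q)}(z)$. Hence
\[
\int_\Gamma\ \sum_{Q\ni z,\ \ell(Q)\ge s(z)}m(Q)\,d\hat\rho(z)\le64\eta\rho(A).
\]
Now average over translations of the grid. If $\ell/8<s\le\ell/4$, a given point of $B'_s(z)$ lies in the same square of side $\ell$ as $z$ with probability at least $\frac12$. Therefore
\[
\int_\Gamma\int_{s(z)}^{1/8}m(z,s)\,\frac{ds}s\,d\hat\rho(z)\le C\eta\rho(A).
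\]
Chebyshev's inequality completes the proof of \eqref{e:bad}.

\step2 We control the slope and the height of the wall near a good point $z$. We have $\kappa(z,\frac18)=c+O(\e)$. So \eqref{e:kappa} and \eqref{e:g1} give
\begin{equation}\label{e:slope}
\kappa(z,s)\in J^+\qquad\text{for }s(z)\le s\le\tfrac18 .
\end{equation}
If $\eta$ is small depending on $c_1$, the conditions $m(z,s)\le\eta$ and $\kappa(z,s)\ge c_1$ imply that $u>0$ in $B_{s/2}(z)\cap\{x_3\ge s/8\}$. Indeed, a rescaled limit of counterexamples with $\eta\to0$ would be a nonzero nonnegative harmonic function in the half-ball with an interior zero. Applying this with $s=4x_3$, we find
\begin{equation}\label{e:height}
x_3\le\max(s(z),|x'-z|)\qquad\text{for all }x\in A\cap\operatorname{supp}\rho .
\end{equation}
We fix such an $\eta$, with also $\eta<c_1/3$ and $\eta\le\delta\delta_0$.

\step3 We claim that, if $\iota$ and $\e$ are small, every good point lies in a standard dyadic square $Q$ with
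\begin{equation}\label{e:square}
\ell(Q)\le\delta\qquad\text{and}\qquad\vartheta(\hat M-\hat N)(Q)\ge\beta_0\hat\rho(Q).
\end{equation}
Suppose not. Take $\iota_n,\e_n\to0$, solutions $u_n$, and good points $z_n\to z_\infty$ which lie in no such square. Put $s_n=s(z_n)\to0$ and
\[
v_n(y)=u_n(z_n+s_ny)/s_n .
\]
These functions are locally bounded, because they are $1$-Lipschitz and $m(z_n,2s_n)\le\eta$. A subsequence converges to a limit solution $v$.

By \eqref{e:g3}, $v$ is even in $y_3$. At the point $z_n+s_ny$ we have $X=z_n\cdot\nabla v_n+s_n(y\cdot\nabla v_n-v_n)$. So \eqref{e:g2} gives $z_\infty\cdot\nabla v=0$, and $v$ depends on two variables.

By \eqref{e:height}, the projected measures of $v_n$ converge weakly to those of $v$. Hence $\rho_v\ne0$, since the closed unit disc has projected mass at least $\eta$. For $s>1$ we also have $\rho_v(B_s)\le\eta s^3$, and $\kappa_v(0,s)\in J^+$ by \eqref{e:slope}.

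By Lemma \ref{l:limits}(2), a blow-down of $v$ is a wedge or a half-space solution. As it is even in $y_3$, its normal is vertical or horizontal. A horizontal normal with slope $c'$ gives $\kappa\le\frac32c'$ and $N(B_1)\ge\frac23c'$. This is incompatible with $\kappa\ge c_1$ and $N(B_1)\le\eta<c_1/3$. So all blow-downs of $v$ are wedges $c'|y_3|$ with $c'\in J^+$.

Since $v$ is even and $\rho_v\neq0$, it is not itself a translate of a wedge. By Lemma \ref{l:limits}(3) it is classical. So Proposition \ref{p:planar} applies to its planar profile. On all sufficiently large squares $Q\subset\R^2$, the projected measures of $v$ therefore satisfy
\[
\vartheta(\hat M_v-\hat N_v)(Q)>\beta_0\hat\rho_v(Q).
\]
Fix a large $k$, and let $Q_n\ni z_n$ be the dyadic square with side in $[2^ks_n,2^{k+1}s_n)$. After rescaling, a subsequence of the $Q_n$ converges to a square of side at least $2^k$. The measure $\hat\rho_v$ is absolutely continuous, so it gives no mass to the boundary of this square. Hence $Q_n$ satisfies \eqref{e:square} for large $n$, a contradiction.

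\step4 Let $\nu=\vartheta(\hat M-\hat N)-\beta_0\hat\rho$, so that $|\nu|\le2\hat\rho$. The maximal dyadic squares satisfying \eqref{e:square} are disjoint, and they cover the good points. On each of them $\nu(Q)\ge0$. Since $g$ is nonnegative and Lipschitz, $\int_Qg\,d\nu\ge-C\delta\hat\rho(Q)$. Outside these squares we use \eqref{e:bad}. Altogether,
\[
\int g\,d\nu\ge-C\delta\rho(A)-C(D+a)/\iota .
\]
Here $C$ is an absolute constant and $\delta$ is arbitrary, so the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
By Proposition \ref{p:regular}, we may assume that $W(0,\infty)=\omega_3$, so that all blow-downs are wedges. Define the continuous function $c(r)\ge0$ by
\[
c(r)^2=\frac3{4\pi}\int_{\mathbb S^2}u_r^2 .
\]
As $r\to\infty$, $u_r$ is $o(1)$-close on each fixed ball to a wedge of slope $c(r)$. It suffices to show that $c(r)$ converges. Indeed, if the limit is $0$, every blow-down vanishes. If it is positive, Corollary \ref{c:sym}(1) shows that the direction is unique as well.

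Suppose that $c(r)$ does not converge. Then it crosses some compact interval $J_0\subset(0,1)\setminus\{c_*\}$ of positive length infinitely often, in both directions. Let $J\subset(0,1)\setminus\{c_*\}$ be a slightly larger compact interval, with sign $\vartheta$. We can choose a sequence of intervals $[R_1,R_2]$, with $R_1\to\infty$, on which $c(r)\in J_0$ and
\begin{equation}\label{e:wrong}
\vartheta\big(c(R_2)-c(R_1)\big)=-|J_0| .
\end{equation}
Below, $o(1)$ refers to this sequence. For $r\in[R_1/100,100R_2]$ we have $c(r)\in J$.

Apply Proposition \ref{p:sym} on this range. The resulting plane passes within $o(R_1)$ of the origin. Move the origin onto it, and rotate it to $\{x_3=0\}$. Then, uniformly for $r\in[R_1/10,10R_2]$,
\[
\sup_{B_8}\big|u_r-c(r)|x_3|\big|=o(1),\qquad\sup_A|u_r-u_r^*|=o(1)\,(r/R_2)^{1/2}.
\]
In the same range, $\kappa(0,r)=c(r)+o(1)$, $r^{-3}\rho(B_r)=o(1)$ and $W(0,r)=\omega_3-o(1)$.

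Let $D_k$, $a_k$ and $\rho_k$ be the quantities $D$, $a$ and $\rho$ for the rescaling $u_{2^k}$, where $R_1\le2^k\le R_2$. Then $\sum a_k=o(1)$, and $\sum D_k=o(1)$ by \eqref{e:weiss}. Set
\[
T=\int_{\{R_1<|x|<R_2\}}|x|^{-3}\,d\rho .
\]
By the choice of $g$, we have $\sum\int g\,d\rho_k=T+o(1)$ and $\sum\rho_k(A)\le CT+o(1)$, with an absolute constant $C$. Integrating \eqref{e:kappa} gives
\begin{align*}
2\pi\big(\kappa(0,R_2)-\kappa(0,R_1)\big)&=\int\big(\max(|x|,R_1)^{-3}-R_2^{-3}\big)_+\,d(M-N)\\
&=\sum_k\int2^{-3k}g(2^{-k}x)\,d(M-N)+o(1).
\end{align*}
Apply Proposition \ref{p:key} to each $u_{2^k}$, with $\delta=\beta_0/(2C)$, and sum over $k$. We obtain
\[
2\pi\vartheta\big(c(R_2)-c(R_1)\big)\ge\frac{\beta_0}2\,T-o(1)\ge-o(1).
\]
This contradicts \eqref{e:wrong}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:cones}]
Suppose that regular cones $U_j$ converge to $c|x_3|$ with $c\in(0,1)\setminus\{c_*\}$. By Corollary \ref{c:sym}(3), after small rotations they are even in $x_3$. So $a=D=0$ in Proposition \ref{p:key}.

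By homogeneity $\kappa(0,s)$ is constant. Hence $\int g\,d(M-N)=0$ by \eqref{e:kappa}, as $g$ is radial. Homogeneity also gives $\rho(A)\le C\int g\,d\rho$. Taking $\delta<\beta_0/C$, we find that $\rho=0$ for large $j$. Then $U_j$ is harmonic in $\{x_3>0\}$ and vanishes on $\{x_3=0\}$. Being even, it is a wedge, and a wedge is not a regular cone.
\end{proof}

\end{document}
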